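\documentclass[reqno,12pt]{amsart}
\usepackage[british]{babel}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}
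\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\title{Counting nilpotent number fields with restricted decomposition type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an asymptotic formula for the number of nilpotent extensions of a number field, ordered by any height, when both the inertia generator and the Frobenius element at every tamely ramified place are restricted. More generally, we count the solutions of embedding problems with nilpotent kernel. The leading constant is a Tamagawa volume of a Brauer--Manin set, and the error term saves a power of the logarithm. We give applications to the Grunwald problem, the Hasse norm principle and moments of Selmer groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

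Malle \cite{Malle} predicted that the extensions of a number field $k$ with a given Galois group and discriminant at most $B$ number asymptotically $cB^a(\log B)^{b-1}$. Loughran and Santens \cite{LS1,LS2} proposed a value for $c$, for general heights, by treating the problem as a case of Manin's conjecture on $BG$.

For abelian groups, following Wright \cite{Wright} and Wood \cite{Wood}, Tavernier \cite[Thm.~1.1]{Tav} proved this for every height, in a refined form where the generators of tame inertia are confined to a given set. Alberts and O'Dorney \cite{AO} count cohomology classes of any finite Galois module, under local conditions which are invariant under unramified twists. Neither theorem allows conditions on Frobenius at infinitely many ramified places. Koymans and Rome \cite{KR} handled conditions of that kind for abelian extensions of $\QQ$ ordered by discriminant. For non-abelian nilpotent groups, asymptotics by discriminant are known when the elements of least index are central \cite{KP1} or commute \cite{ALWW}. Further particular groups and orderings are treated in \cite{KP2,AB,Han}, among others.

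We extend Tavernier's theorem in three ways. The group may be any nilpotent group, with any Galois action. The restriction and the height may depend on Frobenius as well as on inertia. Finally, we obtain an error term. The leading constant remains explicit throughout.

\subsection{Heights and restricted decomposition type}
Let $G$ be a finite group, $N$ a nilpotent normal subgroup, and $\pi:\Gamma_k\to G/N$ a surjection cutting out a field $F$. Fix a multiple $n\geq2$ of the exponent of $N$, and assume $\mu_n\subset F$. By a \emph{$G$-extension} we mean a surjection $\varphi:\Gamma_k\to G$ lifting $\pi$.

This covers homomorphisms to a nilpotent group $G_0$ of exponent $n$. Paired with the cyclotomic character, such a homomorphism is a $G$-extension for exactly one subgroup $G\subseteq G_0\times\Gal(k(\mu_n)/k)$, with $N=G\cap G_0$. Cocycles in a nilpotent $\Gamma_k$-group are covered in the same way.

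The group $G$ acts on $N(-1)=\Hom(\mu_n,N)$ by $(g\gamma)(\zeta)=g\gamma(g^{-1}\zeta)g^{-1}$. Put
\[
\mathcal D=\{(\gamma,g)\in N(-1)\times G:\ \gamma\neq1,\ g\gamma=\gamma\}.
\]
A \emph{decomposition type} is a class of $\mathcal D$ for the equivalence relation generated by $(\gamma,g)\sim(h\gamma,hgh^{-1})$ and $(\gamma,g)\sim(\gamma,\gamma(\zeta)g)$.

Let $S$ be a finite set of places containing the infinite places, those dividing $n$ and those ramified in $F$. For $v\notin S$, a local lift $\varphi_v$ of $\pi$ restricts on inertia to an element $\gamma\in N(-1)$, its \emph{ramification type}. If $\gamma\neq1$, the decomposition type of $\varphi_v$ is the class of $(\gamma,\varphi_v(\Fr))$. It does not depend on the choice of Frobenius element $\Fr$.

Let $w$ be a positive real function on decomposition types. A \emph{height} with weight $w$ is a product $H(\varphi)=\prod_vH_v(\varphi_v)$ of the following kind. For $v\notin S$, the factor $H_v(\varphi_v)$ is $1$ if $\varphi_v$ is unramified and $q_v^{w(\gamma,g)}$ if $\varphi_v$ has type $(\gamma,g)$. For $v\in S$, it is any positive function invariant under conjugation by $N$.

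\begin{thm}\label{main}
Let $R\subseteq\mathcal D$ be a non-empty union of decomposition types, and let $M\subseteq R$ be the subset on which $w$ is least. Put
\[
a=\Big(\min_Rw\Big)^{-1},\qquad b=\frac{|M|}{|G|}.
\]
Let $\Omega$ be a set of tuples $(\varphi_v)_{v\in S}$ of local lifts of $\pi$, stable under conjugation by $N$ at each place. Let $\mathcal W$ be the set of $G$-extensions which lie in $\Omega$ and have type in $R$ at every ramified $v\notin S$. Then for some $\delta>0$,
\[
\#\{\varphi\in\mathcal W:H(\varphi)\leq B\}=cB^a(\log B)^{b-1}+O\big(B^a(\log B)^{b-1-\delta}\big).
\]
The constant $c$ is given by \eqref{const}, and it is positive if and only if $\mathcal W\neq\emptyset$.
\end{thm}

If $R$ and $w$ depend only on $\gamma$, then by Burnside's lemma $b$ is the number of orbits of permitted ramification types of least weight. In general $b$ is only rational. For biquadratic fields with cyclic decomposition groups it is $3/2$, in agreement with \cite{Rome}.

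\subsection{The leading constant via stacks}
Let $L\subseteq N$ be generated by the images of the $\gamma$ occurring in $M$. The height is \emph{balanced} if $L=N$. For a surjection $\psi:\Gamma_k\to G/L$ lifting $\pi$, the lifts of $\psi$ to $G$ form a gerbe $\cX_\psi$, with
\[
\Br\cX_\psi=H^2(G\times_{G/L}\Gamma_k,\overline k^\times).
\]
Call a local lift of $\psi$ \emph{$M$-integral} if it is unramified or has type in $M$. Let $\cX_\psi(\mathbb A_k)_M$ be the restricted product of the sets of local lifts with respect to the $M$-integral ones. Let $\Br_M\cX_\psi$ consist of the classes vanishing on all $M$-integral lifts at almost all places.

Give each local lift the mass $\tau_v(\varphi_v)=|L|^{-1}H_v(\varphi_v)^{-a}$, and put
\[
\tau_\psi=(\Res_{s=1}\zeta_k(s))^b\prod_{v\mid\infty}\tau_v\prod_{v\nmid\infty}(1-q_v^{-1})^b\tau_v,
\]
with places ordered by norm. Let $W_\psi^{\Br}\subseteq\cX_\psi(\mathbb A_k)_M$ be the set of points which satisfy the conditions $\Omega$ and $R$ and are orthogonal to $\Br_M\cX_\psi$.

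\begin{thm}\label{stacky}
The groups $\Br_M\cX_\psi/\Br k$ are finite, and
\begin{equation}\label{const}
c=\frac{a^{b-1}}{\Gamma(b)}\cdot\frac{|L|}{|\Hom_G(L,\mu_n)|}\sum_\psi|\Br_M\cX_\psi/\Br k|\;\tau_\psi(W_\psi^{\Br}).
\end{equation}
The sum converges, and it has one term if the height is balanced.
\end{thm}

Suppose that $R$ and $w$ depend only on $\gamma$. For $G=G_0\times\Gal(k(\mu_n)/k)$ and $R=\mathcal D$, this is the prediction of Loughran and Santens for the nilpotent group $G_0$, once the fields meeting $k(\mu_n)$ non-trivially are removed. For abelian $G_0$, summing over the subgroups $G$ recovers the asymptotic of \cite[Thm.~1.1]{Tav}. Indeed, the largest exponents are attained by $L\times\Gal(k(\mu_n)/k)$, whose Brauer--Manin set contains the trivial homomorphism.

\subsection{Equidistribution and the Grunwald problem}
Since $S$ and $\Omega$ are arbitrary, \eqref{const} shows that for a balanced height the $G$-extensions are equidistributed in the Brauer--Manin set with respect to $\tau_\pi$. Taking $w$ constant gives the following.

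\begin{cor}\label{grunwald}
Suppose that the ramification types occurring in $R$ generate $N$. Let $(\varphi_v)\in\cX_\pi(\mathbb A_k)_R$ be orthogonal to $\Br_R\cX_\pi$ and $R$-integral outside $S$. Then infinitely many $G$-extensions are $N$-conjugate to $\varphi_v$ at each $v\in S$ and $R$-integral at all other places.
\end{cor}

The existence of a global lift of $\pi$ is not assumed here. Without the restriction $R$, results of this kind are due to Harpaz and Wittenberg \cite{HW} for supersolvable groups and to Demeio \cite{Dem} for solvable groups.

\subsection{Examples}
The next two problems involve Frobenius at all ramified places.

\begin{cor}\label{hnp}
Let $G_0$ be a finite nilpotent group. Order the Galois extensions of $k$ with group $G_0$ by discriminant or by the product of ramified primes. The number up to $B$ which fail the Hasse norm principle is either bounded or asymptotic to $cB^a(\log B)^{b-1}$, for some $a,b,c>0$.
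\end{cor}

\begin{cor}\label{selmer}
Let $J$ be an abelian variety over $k$, and let $r,m\geq1$. There are $c>0$ and a rational number $b\geq1$ such that
\[
\sum_\chi|\Sel_{2^r}(J^\chi)|^m\sim cB(\log B)^{b-1},
\]
where $\chi$ runs over the quadratic characters whose conductor has norm at most $B$.
\end{cor}

Abelian cases of the first problem over $\QQ$ are in \cite{Rome,KR}. For the second, Smith \cite{Smith} determined the distribution of these Selmer groups under hypotheses on $J$, and Koymans and Smith \cite{KS} study when Selmer moments are unbounded.

\begin{rem}
We do not treat kernels which are not nilpotent. For dihedral groups of order $2p$, with $p$ odd, the corresponding statement includes open cases of the Cohen--Lenstra heuristics. Our implied constants are ineffective, because we use Siegel's theorem.
\end{rem}

\subsection{Structure}
After preliminaries in \S\ref{s2}, we state in \S\ref{s3} a version of the theorem in which only boundedly many ramified places vary. It is accompanied by a cancellation statement for counts twisted by a class in $H^3$, that is, by an arithmetic Chern--Simons invariant in the sense of Kim \cite{Kim}.

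The abelian case is treated in \S\ref{s4}, using linked variables as in Fouvry and Kl\"uners \cite{FK}. In \S\ref{s5} we induct on the nilpotency class. Poisson summation turns a count into a twisted count of smaller class, and Cauchy--Schwarz turns a twisted count into an untwisted count of the same class. The idea of differencing over cubes of primes is Smith's \cite{Smith}. In \S\ref{s6} we deduce Theorems \ref{main} and \ref{stacky}, and in \S\ref{s7} we treat the examples.

\subsection{Notation}
We fix $k$, $F$ and $n$.
\begin{itemize}
\item $\Gamma_v$ is the absolute Galois group of $k_v$, and $q_v$ is the size of its residue field. For a finite set $T$ of places, $Q(T)=\prod_{v\in T,\,v\nmid\infty}q_v$.
\item $k_S$ is the maximal extension unramified outside $S$, and $\Gamma_S=\Gal(k_S/k)$. Here $S$ always contains the infinite places, those dividing $n$ and those ramified in $F$.
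\item $\mu=\bigcup_r\mu_{n^r}$, written additively, and $\ee(x)=e^{2\pi ix}$.
\item $\widehat A=\Hom(A,\mu_n)$ and $A^\vee=\Hom(A,\QQ/\ZZ)$.
\item Cochains are continuous and normalised, and inflations are not written. For a $2$-cochain $\fb$ and commuting elements $g,h$ acting trivially on $\mu$, we put $[g,h]_\fb=\fb(g,h)-\fb(h,g)$.
\end{itemize}

\section{Brauer groups and duality}\label{s2}

We use local duality and Poitou--Tate duality, with the cochain description of the pairing between $\Sha^1$ and $\Sha^2$, as in \cite[I.2, I.4]{Milne}. We have $H^3(\Gamma_v,\mu)=0$ for all $v$; at a real place this group is $\mu/2\mu$. Hence $H^3(\Gamma_S,\mu)=0$ by \cite[I.4.10]{Milne}. The invariants at $S$ of a class in $H^2(\Gamma_S,\mu)$ sum to zero.

\subsection{Residues}
For a finite place $v\nmid n$, let $\Gamma_v^t=I\rtimes\widehat\ZZ$ be the quotient of $\Gamma_v$ with inertia group $I=\varprojlim\mu_{n^r}$. The kernel has order prime to $n$, so it does not affect our cohomology groups. We regard $\Hom(I,\mu)$ as a subgroup of $\QQ/\ZZ$.

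\begin{lem}\label{residue}
Let $\cG$ be a profinite group acting on $\mu$, and hence on $I$, and let $\fb\in Z^2(\cG,\mu)$. Let $\gamma:I\to\cG$ be a homomorphism whose image acts trivially on $\mu$. Let $C(\gamma)$ be its stabiliser for the action $(g\gamma)(\tau)=g\gamma(g^{-1}\tau)g^{-1}$. There is a homomorphism $\partial_\gamma\fb:C(\gamma)\to\QQ/\ZZ$ such that
\[
\inv_v\varphi^*\fb=\partial_\gamma\fb(\varphi(\Fr))
\]
for every $\varphi:\Gamma_v^t\to\cG$ extending $\gamma$ and compatible with the actions on $\mu$. If $g$ acts trivially on $\mu$, then $\partial_\gamma\fb(g)=\pm[g,\gamma(\cdot)]_\fb$, with a universal sign. If $\gamma$ factors through $\mu_n$, then $n\partial_\gamma\fb=0$.
\end{lem}

\begin{proof}
Lift $\gamma$ to a homomorphism $\tilde\gamma$ into the extension of $\cG$ by $\mu$ defined by $\fb$. Then $g\mapsto(g\tilde\gamma)/\tilde\gamma$ is a homomorphism $C(\gamma)\to\Hom(I,\mu)$, independent of $\tilde\gamma$. Its pullback by $\varphi$ is the image of $\varphi^*\fb$ under
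\[
H^2(\Gamma_v^t,\mu)\cong H^1(\widehat\ZZ,\Hom(I,\mu)),
\]
and this isomorphism is the invariant up to sign. The second claim follows from the construction. For the last, $\mu$ is $n$-divisible, so $\tilde\gamma$ may be chosen to factor through $\mu_n$.
\end{proof}

Let $A$ be a finite unramified $\Gamma_v$-module killed by $n$. Identify $\widehat A(-1)=A^\vee$ and $A(-1)=\widehat A^\vee$. Applying the lemma to the cup product on $(A\times\widehat A)\rtimes\Gamma_v^t$ gives a universal sign $s$ with
\begin{equation}\label{tate}
\inv_v(x\cup u)=\begin{cases}s\chi(x(\Fr))&\text{if $x$ is unramified and $u$ has type $\chi$},\\-s\gamma(u(\Fr))&\text{if $u$ is unramified and $x$ has type $\gamma$}.\end{cases}
\end{equation}

\subsection{Descent of Brauer classes}
Let $1\to N\to\cG\to\Pi\to1$ be an extension of profinite groups, where $N$ is finite of exponent dividing $n$ and $\Pi$ acts on $\mu$. Put $C^\bullet(\cG/\Pi)=C^\bullet(\cG,\mu)/C^\bullet(\Pi,\mu)$. For $\omega\in Z^3(\cG,\mu)$ define
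\[
\Br(\cG/\Pi,\omega)=\{\fb\in C^2(\cG/\Pi):d\fb=\omega\}/dC^1(\cG/\Pi).
\]
This is either empty or a torsor under $\Br(\cG/\Pi)=\Br(\cG/\Pi,0)$. The Hochschild--Serre spectral sequence gives $H^1(C^\bullet(\cG/\Pi))=\widehat N^\Pi$ and an exact sequence
\begin{equation}\label{HS}
0\to H^1(\Pi,\widehat N)\to\Br(\cG/\Pi)\to H^2(N,\mu)^\Pi\to H^2(\Pi,\widehat N).
\end{equation}
Classes in the first group are called \emph{algebraic}.

When $\Pi=\Gamma_S$ we omit it from the notation. In that case every class has a representative with $d\fb=\omega$ exactly, unique up to coboundaries and $Z^2(\Gamma_S,\mu)$.

\begin{lem}\label{descent}
Let $\Pi'\to\Pi$ be a surjection with kernel $K$, and let $\cG'=\cG\times_\Pi\Pi'$. For $\fb\in\Br(\cG'/\Pi',\omega)$, the map $[\cdot,\cdot]_\fb:N\times K\to\mu$ is bi-additive and equivariant. Inflation identifies $\Br(\cG/\Pi,\omega)$ with the set of $\fb$ for which this pairing is zero.
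\end{lem}

\begin{proof}
The map $C^\bullet(\cG/\Pi)\to C^\bullet(\cG'/\Pi')$ is injective. Its cokernel $\mathcal Q^\bullet$ is the total cofibre of the square formed by the cochain complexes of $\Pi,\cG,\Pi',\cG'$. By Hochschild--Serre, it computes the hypercohomology of $\Pi$ with coefficients in the corresponding cofibre for $1,N,K,N\times K$.

By the K\"unneth formula, the latter cofibre has no cohomology in degrees below $2$. Its $H^2$ is $\Hom(N^{\rm ab}\otimes K^{\rm ab},\mu)$, via $[\cdot,\cdot]$. Thus $H^1(\mathcal Q^\bullet)=0$, and $H^2(\mathcal Q^\bullet)$ is the group of equivariant pairings. Since $\fb$ maps to a cocycle of $\mathcal Q^\bullet$, the lemma follows.
\end{proof}

\subsection{Two consequences of duality}
Let $A$ be a finite $\Gamma_S$-module killed by $n$.

\begin{lem}[Poisson summation]\label{poisson}
Let $o\in Z^2(\Gamma_S,A)$. For $v\in S$, let $f_v$ be a function on $\{z_v\in C^1(\Gamma_v,A):dz_v=o\}$ which is invariant under coboundaries. Then
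\[
\sum_{\substack{z\in C^1(\Gamma_S,A)\\dz=o}}\prod_{v\in S}f_v(z)=\sum_{u\in Z^1(\Gamma_S,\widehat A)}\ \prod_{v\in S}\frac1{|A|}\sum_{dz_v=o}f_v(z_v)\,\ee(\inv_v(\ep_u-z_v\cup u)),
\]
where $\ep_u\in C^2(\Gamma_S,\mu)$ satisfies $d\ep_u=o\cup u$.
\end{lem}

\begin{proof}
If $o$ is non-trivial at some place, both sides vanish. Suppose that $o$ is a non-zero element of $\Sha^2(\Gamma_S,A)$. Then the left side is zero. Translating $u$ by a locally trivial cocycle $u_0$ multiplies the right side by the exponential of the Poitou--Tate pairing of $o$ and $u_0$. So the right side is also zero.

Otherwise $o=dz_0$, and we take $\ep_u=z_0\cup u$. The identity is then the Poisson formula of \cite[\S2]{AO}. That formula gives each local class the mass $1/|A^{\Gamma_v}|$ and has constant $|A^{\Gamma_S}|/|\widehat A^{\Gamma_S}|$. The constant disappears when we count cocycles in place of classes.
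\end{proof}

\begin{lem}\label{linear}
Let $o\in Z^2(\Gamma_S,\widehat A)$.
\begin{enumerate}
\item Let $\cG$ be a profinite group over $\Gamma_S$, let $x\in Z^1(\cG,A)$, and suppose that $d\ep=o\cup x$. Let $g\in\cG$ map to $1$, and put $a=x(g)$. Then conjugation by $g$ carries $(x,\ep)$ to $(x-da,\ep-o\cup a)$, up to a coboundary in the second entry.
\item If $o$ is not a coboundary, there are $x_0\in Z^1(\Gamma_S,A)$ and $a_v\in A$ with $x_0|_{\Gamma_v}=da_v$ for $v\in S$, such that
\[
\sum_{v\in S}\inv_v(\ep_0-o\cup a_v)\neq0,\qquad\text{where }d\ep_0=o\cup x_0.
\]
\item Every equivariant alternating pairing $A\times A\to\mu_n$ equals $[\cdot,\cdot]_\fb$ for some $\fb\in\Br(A\rtimes\Gamma_S)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $\sigma'=g\sigma g^{-1}$ and $h(\sigma)=\ep(\sigma',g)-\ep(g,\sigma)$. Then
\[
d\ep(g,\sigma,\tau)-d\ep(\sigma',g,\tau)+d\ep(\sigma',\tau',g)=\ep(\sigma,\tau)-\ep(\sigma',\tau')+dh(\sigma,\tau).
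\]
The left side is $(o\cup a)(\sigma,\tau)$, and $x(\sigma')=x(\sigma)+a-\sigma a$.

(2) If $o$ is non-trivial at some place, take $x_0=0$ and use local duality. Otherwise the sum is the perfect pairing between $\Sha^2(\Gamma_S,\widehat A)$ and $\Sha^1(\Gamma_S,A)$.

(3) The group $H^2(A,\mu)$ consists of the alternating pairings. Let $o$ represent the image of our pairing under the last map of \eqref{HS}. Then $o\cup x=d\ep$ on $A\rtimes\Gamma_S$, where $x$ is the tautological cocycle, and we may assume $\ep|_{\Gamma_S}=0$. Given $x_0$ and $a_v$ with $x_0|_{\Gamma_v}=da_v$, take $\ep_0=x_0^*\ep$. By (1), each $\ep_0-o\cup a_v$ is a coboundary. So $o$ is a coboundary by (2).
\end{proof}

\section{Counting with boundedly many varying places}\label{s3}

In \S\S\ref{s3}--\ref{s5}, the group $N$ and the set $S$ are allowed to vary.

\begin{defi}
A \emph{problem} consists of the following data.
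\begin{itemize}
\item An extension $1\to N\to\cG\to\Gamma_S\to1$, with $N$ finite nilpotent of exponent dividing $n$. We require that the preimage of $\Gal(k_S/F)$ act trivially on the factors of some $\cG$-normal series of $N$.
\item A cocycle $\omega\in Z^3(\cG,\mu)$.
\item Non-empty finite sets $P_1,\dots,P_t$ of finite places, and types $\gamma_1,\dots,\gamma_t\in N(-1)$.
\end{itemize}
It is \emph{$D$-rich} if the types occurring at least $D$ times generate $N$ as a normal subgroup of $\cG$. All our problems are at least $1$-rich.
\end{defi}

By class field theory, $|\Hom(\Gal(k_S/F),\ZZ/n\ZZ)|\leq C^{|S|}$. By d\'evissage, bounds of the same shape hold for $|\Br(\cG)|$ and for the number of sections of $\cG\to\Gamma_S$. They also hold for $H^1$ of the abelian subquotients of $N$ and of their duals. We use these \emph{trivial bounds} freely.

\subsection{The twisted count}
An embedding $j:\overline k\to\overline k_v$ gives a map $\Gamma_v\to\Gamma_S$. A \emph{local point} is a pair $(\varphi_v,\ep_v)$, where $\varphi_v:\Gamma_v\to\cG$ lifts this map and $d\ep_v=\varphi_v^*\omega$. We take $\ep_v$ modulo coboundaries. If $v\notin S$ and $\varphi_v$ is unramified, there is a unique choice $\ep^{\rm nr}$ inflated from $\widehat\ZZ$.

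A \emph{test function} $f$ has a component $f_v$ for each $v\in S$, and one for each index $i$ and each $v\in P_i\setminus S$. A component is a measurable function of $j|_{k_S}$ and a local point. It satisfies $|f_v|\leq1$ and
\[
f_v(\varphi_v,\ep_v+\ep')=\ee(\inv_v\ep')f_v(\varphi_v,\ep_v)\qquad(\ep'\in Z^2(\Gamma_v,\mu)).
\]
A component with index $i$ must vanish unless $\varphi_v$ has ramification type exactly $\gamma_i$. When $\omega=0$ we put $\ep_v=0$ and write $f_v(\varphi_v)$. Changing $\omega$ by a coboundary only relabels the test functions.

Choose $v_i\in P_i$ uniformly at random, and put $V=\{v_1,\dots,v_t\}$. At each place choose an embedding according to Haar measure. All these choices are independent. Define
\[
\Lambda(f)=\EE\sum_{\varphi}\prod_{v\in S\cup V}f_v(\varphi_v,\ep_v).
\]
Here $\varphi$ runs over the homomorphisms $\Gamma_{S\cup V}\to\cG$ over $\Gamma_S$, and $\ep\in C^2(\Gamma_{S\cup V},\mu)$ satisfies $d\ep=\varphi^*\omega$. By reciprocity the product does not depend on $\ep$. The sum is taken to be zero unless the $v_i$ are distinct and outside $S$.

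For $\fb$ with $d\fb=\omega$ and $v\in S$, put
\[
I_v(\fb)=\EE\,\frac1{|N|}\sum_{\varphi_v}f_v(\varphi_v,\varphi_v^*\fb).
\]
Define $I_i(\fb)$ by the same formula at the random place $v_i$. The expected main term is
\[
\Lambda_0(f)=\kappa(\cG)\sum_{\fb\in\Br(\cG,\omega)}\prod_{v\in S}I_v(\fb)\prod_{i=1}^tI_i(\fb),\qquad\kappa(\cG)=\frac{|N|}{|\widehat N^{\Gamma_S}|}.
\]

We call $f$ \emph{symmetric} if its components outside $S$ are invariant under the automorphisms of $\Gamma_v^t$ which fix $I$ pointwise and send $\Fr$ to $\tau\Fr$, for $\tau\in I$. These automorphisms preserve $\inv_v$.

When $\omega=0$, we call a symmetric $f$ \emph{frobenian of level $\ell$} if its components with index $i$ are given by $f_i(\varphi_v(\Fr))$. Here $f_i$ is a function on $C(\gamma_i)$ which factors through a quotient of $\cG$ of order at most $\ell$.

\subsection{The error term}
For a finite set $T$ of places, let $\Delta_d(T)$ be the largest of the following numbers, over all $i$:
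\begin{itemize}
\item the probability that $v_i\in T$;
\item the total variation distance between the law of the random element $\Fr_{v_i}\in\Gal(K/k)$ and the uniform law, for $K/k$ Galois of degree at most $d$ and unramified outside $T$.
\end{itemize}
Put $\cE_d(S)=\EE\,\Delta_d(S\cup V_d)$, where $V_d$ consists of $d$ independent samples from each $P_i$.

A quantity is \emph{negligible} if it is at most $C^{|S|}\cE_d(S)^\delta$ in absolute value. Here $C,d,\delta>0$ depend only on $k,F,n,t$ and on bounds for $|N|$ and the level. Coincidences between places contribute negligibly. Negligibility is preserved by square roots and by sums of $C^{|S|}$ terms. By Jensen's inequality, it is also preserved if we add boundedly many random places to $S$ and then average over them.

\begin{thm}\label{core}
Consider a $D$-rich problem, where $D$ is sufficiently large in terms of $|N|$ and $\ell$.
\begin{enumerate}
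\item If $\omega$ is not a coboundary and $f$ is symmetric, then $\Lambda(f)$ is negligible.
\item If $\omega=0$ and $f$ is frobenian of level $\ell$, then $\Lambda(f)-\Lambda_0(f)$ is negligible.
\end{enumerate}
\end{thm}

\begin{lem}\label{basic}
\begin{enumerate}
\item Every $\varphi$ contributing to $\Lambda(f)$ maps $\Gal(\overline k/k_S)$ onto $N$. If $\omega=0$, we may average the $f_v$ over conjugation by the centre of $N$ without changing $\Lambda$ or $\Lambda_0$.
\item If $f$ is frobenian, then up to a negligible error
\[
I_i(\fb)=\int_{C(\gamma_i)}f_i(g)\,\ee(\partial_{\gamma_i}\fb(g))\,dg,
\]
where $dg$ is the Haar probability measure on $\cG$.
\item Suppose moreover that $\cG$ and the $f_i$ are pulled back from an extension $\cG_1$ of $\Gamma_{S_1}$, where $S_1\subseteq S$. Then the classes outside $\Br(\cG_1)$ contribute negligibly to $\Lambda_0(f)$.
\end{enumerate}
\end{lem}

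\begin{proof}
(1) The image in $N^{\rm ab}$ is a submodule containing the images of the $\gamma_i$, so it is everything. A subgroup of a nilpotent group which surjects onto the abelianisation is the whole group. Changing an embedding by $g\in\Gal(\overline k/k_S)$ conjugates $\varphi_v$ by $\varphi(g)$, which gives the second claim.

(2) The local lifts of type $\gamma_i$ correspond to the elements of $C(\gamma_i)$ above $\Fr_v$. Apply Lemma \ref{residue}, noting that the integrand factors through a quotient of $\cG$ of bounded order.

(3) Let $K=\ker(\Gamma_S\to\Gamma_{S_1})$. Each $f_i$ is invariant under $K\subseteq C(\gamma_i)$. So the integral vanishes unless $[\gamma_i(\cdot),K]_\fb=0$. If this holds for all $i$, then $[N,K]_\fb=0$ by equivariance, and Lemma \ref{descent} applies.
\end{proof}

\section{The abelian case}\label{s4}

In this section $N=A$ is abelian and $\Pi=A\rtimes\Gamma_S$. We write the natural map $\cG\times_{\Gamma_S}\Pi\to\cG$ as $(\varphi,x)\mapsto\varphi+x$. We consider two situations.
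\begin{itemize}
\item[(a)] $\omega=0$. In this case put $\lambda=\theta=\alpha=0$.
\item[(b)] $\cG=\Pi$, and $\omega=\lambda$ is \emph{additive}. This means that for some $2$-cochain $\theta$ on $A^2\rtimes\Gamma_S$,
\begin{equation}\label{additive}
\lambda(x+y)-\lambda(x)-\lambda(y)=d\theta(x,y).
\end{equation}
\end{itemize}
In (b) we may assume that $\lambda|_{\Gamma_S}=0$ and $\theta(x,0)=\theta(0,y)=0$.

Consider a class in $H^2(A^r\rtimes\Gamma_S,\mu)$ which vanishes whenever one of the $r$ coordinates is zero. By Hochschild--Serre and K\"unneth, it is zero if $r=3$. If $r=2$, it is the cup product for an equivariant pairing. Hence, modulo coboundaries,
\begin{align}
\theta(x,y)+\theta(x+y,y')&=\theta(x,y+y')+\theta(y,y'),\label{assoc}\\
\theta(x,y)-\theta(y,x)&=x\cup_\alpha y,\label{comm}
\end{align}
for an equivariant symmetric pairing $\alpha:A\times A\to\mu_n$. We also view equivariant pairings as equivariant maps $A(-1)\to A^\vee$.

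For $v\notin S$, the unramified cocycles $y$ form a group isomorphic to $A$ under $y\mapsto y(\Fr)$. By \eqref{assoc}, this group acts on local points by
\[
y\cdot(\varphi_v,\ep_v)=(\varphi_v+y,\ \ep_v+\ep_y^{\rm nr}+\theta(\varphi_v,y)).
\]
It permutes the $\varphi_v$ of a given ramification type simply transitively. We say that $f$ has \emph{charges} $\chi_1,\dots,\chi_t\in A^\vee$ if this action multiplies the components with index $i$ by $\ee(\chi_i(y(\Fr)))$. Every test function is a sum of $|A|^t$ functions which have charges.

\begin{lem}\label{uncharged}
If $\omega=0$ and all charges are zero, then $\Lambda(f)-\Lambda_0(f)$ is negligible, and only algebraic classes contribute to $\Lambda_0(f)$.
\end{lem}

\begin{proof}
By Lemma \ref{residue}, the function $\ee(\inv_v\varphi_v^*\fb)$ has charge $\pm[\cdot,\gamma_i]_\fb$. If $\fb$ is not algebraic, one of these charges is non-zero, and then $I_i(\fb)=0$.

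Now use Lemma \ref{basic}(1), and apply Lemma \ref{poisson} over $S\cup V$ to a cocycle $o$ defining $\cG$. Only the $u$ unramified at $V$ contribute. The cocycles $\ep_u-z\cup u$ represent the algebraic classes, each of them $\kappa(\cG)$ times. So the two sides differ only through coincidences of places.
\end{proof}

\begin{lem}\label{linked}
In either situation, suppose that the problem is $2$-rich and that $f$ has charges $\chi_i$. Then $\Lambda(f)$ is negligible unless
\begin{equation}\label{unlinked}
\chi_q\circ\sigma\gamma_p+\sigma\big(\chi_p\pm\alpha(\gamma_p)\big)\circ\gamma_q=0
\end{equation}
for all indices $p\neq q$ and all $\sigma\in\Gamma_S$. The sign is universal.
\end{lem}

\begin{proof}
A component with index $q\neq p$ is a scalar of modulus at most $1$ times a function of the same charge and of modulus $1$. Apply Cauchy--Schwarz in all the random variables except $v_p$ and its embedding. This removes the scalars, and replaces $v_p$ by two independent places $v_p,v_p'$. We obtain a sum over pairs $(\varphi,\varphi')$.

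The difference $x=\varphi-\varphi'$ is a cocycle on $\Gamma_{S^+}$, where $S^+=S\cup\{v_p,v_p'\}$. Fix $x$, and choose $\ep_x$ on $\Gamma_{S^+}$ with $d\ep_x=x^*\lambda$. We may take $\ep_\varphi=\ep_{\varphi'}+\ep_x+\theta(\varphi',x)$.

The sum over $\varphi'$ is then an untwisted count over $S^+$. Its component with index $q$ is $\ee(\chi_q(x(\Fr)))$, which has charge zero. Its component at $v_p$ is supported where $x$ has type $\gamma_p$ and $\varphi'$ is unramified. By \eqref{comm} and \eqref{tate}, it transforms under unramified twists of $\varphi'$ by $\chi'=\chi_p\pm\alpha(\gamma_p)$.

Lemma \ref{uncharged} expresses this count as a sum over $u\in H^1(\Gamma_{S^+},\widehat A)$. We normalise the sign of $u$ so that the local kernel is $\ee(\inv_v(\varphi'\cup u))$. By \eqref{tate}, the factor at $v_p$ vanishes unless $(x,u)$ has type $(\gamma_p,-s\chi')$ for some embedding. Up to a negligible error, the factor with index $q$ is
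\[
\int_{\sigma\gamma_q=\gamma_q}\ee\big(\chi_q(x(\sigma))-s\gamma_q(u(\sigma))\big)\,d\sigma.
\]
Translate $\sigma$ on the left by the inertia groups above $v_p$. This shows that the integral vanishes unless \eqref{unlinked} holds.
\end{proof}

\begin{prop}\label{abelian}
Suppose that the problem is $(|A|+1)$-rich.
\begin{itemize}
\item[(a)] Let $\omega=0$, and let $f$ be symmetric with charges $\chi_i$. Then $\Lambda(f)$ is negligible unless, for some $\fb\in\Br(\cG)$, the function $\ee(\inv_v\varphi_v^*\fb)$ has charges $-\chi_i$.
\item[(b)] If $\lambda$ is additive and not a coboundary, then $\Lambda(f)$ is negligible for every $f$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $f$ has charges satisfying \eqref{unlinked}. If the pair $(\gamma_q,\chi_q)$ occurs twice, then \eqref{unlinked} holds for every $p$, including $p=q$. By the pigeonhole principle, such $\gamma_q$ generate $A$ as a module. So any linear relation between the $\sigma\gamma_p$ also holds between the $\sigma\chi_p$. It follows that $\chi_i=\beta(\gamma_i)$ for all $i$, for some equivariant pairing $\beta$.

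(a) By \eqref{unlinked}, $\beta$ is antisymmetric. Suppose that $\Lambda(f)\neq0$. The automorphism $\Fr\mapsto\tau\Fr$ acts as the unramified twist by $\gamma_i(\tau)$. Symmetry therefore gives $\chi_i\circ\gamma_i=0$, and so $\beta$ is alternating.

Average $f$ over conjugation. Choose $V$ and embeddings for which the sum over $\varphi$ is non-zero. The pullback $\cG'$ of $\cG$ to $\Gamma_{S\cup V}$ then splits. By Lemma \ref{linear}(3), some $\fb\in\Br(\cG')$ has commutator pairing $\pm\beta$ on $A$. We choose the sign which cancels the charges.

Multiplying $f$ by $\ee(\inv_v\varphi_v^*\fb)$ does not change the sum. By Lemma \ref{poisson}, after changing $\fb$ by an algebraic class, we have
\[
\sum_{\varphi_v}f_v(\varphi_v)\,\ee(\inv_v\varphi_v^*\fb)\neq0\qquad(v\in V).
\]
Let $K=\ker(\Gamma_{S\cup V}\to\Gamma_S)$. An inertia element $\tau$ at $v_i$ maps to $(\gamma_i(\tau),\tau)\in A\times K$. By Lemma \ref{residue}, the non-vanishing forces $[A,\tau]_\fb=0$. These inertia groups normally generate $K$. So $\fb\in\Br(\cG)$ by Lemma \ref{descent}.

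(b) Adding $\pm x\cup_\beta y$ to $\theta$ makes all charges zero. Applying Lemma \ref{linked} to the new $\theta$, we may assume that $\alpha=0$.

We first show that $\lambda$ is cohomologous to a cocycle $o\cup x$. Put $c(a,a')=[(a,0),(0,a')]_\theta$. Evaluating \eqref{additive} on shuffle products gives the hexagon identities. So $(\lambda|_A,\pm c)$ is an abelian $3$-cocycle. By the theorem of Eilenberg and Mac Lane \cite[Thm.~26.1]{EM}, its class is determined by the quadratic form $\nu(a)=c(a,a)$.

Now $c(a,a')+c(a',a)=\alpha(a,a')=0$. Hence $\nu$ is a homomorphism to $\mu[2]\subseteq\mathbb F_2$. The same form arises from the pair $(0,c')$, where $c'(a,a')=\nu(a)\nu(a')$. Thus $\lambda|_A$ is a coboundary. We may assume that it is zero, and then $c$ is bilinear.

The cocycle $\lambda$ now has a Hochschild--Serre class in $H^1(\Gamma_S,H^2(A,\mu))$. Identify $H^2(A,\mu)$ with the alternating forms. By \eqref{additive}, this class is represented by $\sigma\mapsto\pm(\sigma c-c)$. In particular $\nu$ is invariant, and so is $c'$. The form $c-c'$ is alternating and has the same coboundary as $c$. So the class vanishes.

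We may therefore assume that $\lambda=o\cup x$, where $o\in Z^2(\Gamma_S,\widehat A)$ is not a coboundary. Then $\theta$ is a cocycle, so it is a cup product modulo coboundaries.

Fix the restrictions of all embeddings to $k_S$. By Lemmas \ref{basic}(1) and \ref{linear}(1), averaging over their extensions to $\overline k$ makes each $f_v$ with $v\in S$ invariant under
\[
(x,\ep)\mapsto(x+da,\ep+o\cup a),\qquad a\in A.
\]
Take $x_0,a_v,\ep_0$ from Lemma \ref{linear}(2). In the sum, replace $(\varphi,\ep)$ by $(\varphi+x_0,\ep+\ep_0+\theta(\varphi,x_0))$. The factors at $V$ are unchanged, as the charges are zero. The factor at $v\in S$ is multiplied by $\ee(\inv_v(\ep_0-o\cup a_v))$. The product of these numbers is not $1$, so the sum is zero.
\end{proof}

\begin{cor}\label{base}
Theorem \ref{core}(2) holds when $N$ is abelian.
\end{cor}

\begin{proof}
By linearity, assume that $f$ is symmetric and has charges. If no class cancels them, then $\Lambda_0(f)=0$ and Proposition \ref{abelian}(a) applies. If $\fb$ cancels them, multiply $f$ by $\ee(\inv_v\varphi_v^*\fb)$. This changes neither $\Lambda$ nor $\Lambda_0$, and Lemma \ref{uncharged} applies.
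\end{proof}

\section{Induction on the nilpotency class}\label{s5}

Theorem \ref{core} follows from Corollary \ref{base} and the two propositions below. All the kernels constructed here have exponent dividing $n$, and they inherit the condition on $\Gal(k_S/F)$.

\subsection{Differencing}

\begin{prop}\label{weyl}
Let $c\geq1$. If Theorem \ref{core}(2) holds for all $N$ of class at most $c$, then so does Theorem \ref{core}(1).
\end{prop}

\begin{proof}
\emph{Step 1: the degree of a cocycle.}
Let $\cG^{[r]}\subseteq\cG^{\{0,1\}^r}$ be the cube group, as in \cite{HK}. It is generated by the diagonal and by the elements equal to some $a\in N$ on a facet and to $1$ elsewhere. We say that $\omega$ has \emph{degree less than $r$} if
\[
\sum_{e\in\{0,1\}^r}(-1)^{|e|}\mathrm{pr}_e^*\omega=0\quad\text{on }\cG^{[r]},
\]
as a cochain.

Every class has a representative of degree bounded in terms of $|N|$. Indeed, $H^3(\cG,\mu)$ is killed by $|N|^3$, by Hochschild--Serre. So we may represent its $p$-part by a cocycle with values in some $\mu_{p^h}$, with $h$ bounded. We may take this cocycle to be inflated from the quotient of $\cG$ by the prime-to-$p$ part of $N$.

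Let $N_p$ be the Sylow $p$-subgroup of $N$. On each coset of $N_p^3$, the cocycle extends to a linear map on $(\ZZ/p^h\ZZ)[N_p^3]$. In this ring, a product of facet elements has the form $\prod_l(1+1_{\Phi_l}(e)(a_l-1))$, where the $\Phi_l$ are facets. On expanding, any term involving fewer than $r$ facets is independent of some coordinate of $e$. So the alternating sum over $e$ lies in the $r$th power of the augmentation ideal. This power is zero for large $r$.

We induct on $r$. For $r=0$ we have $\omega=0$, and there is nothing to prove. We run the induction twice: first for groups $\cG\cong A\rtimes\Gamma_S$ with $A$ abelian, and then in general.

\emph{Step 2: Cauchy--Schwarz.}
Put $A=N^{\rm ab}$, $\Pi=A\rtimes\Gamma_S$, $\cG^2=\cG\times_{\Gamma_S}\cG$ and $\omega'=\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega$. The map $(g,h)\mapsto gh^{-1}$ induces a surjection $\varrho:\cG^2\to\Pi$. Its kernel is
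\[
N'=\{(g,h)\in N^2:g\equiv h\bmod[N,N]\}.
\]
This has class at most $c$, and it is the normal closure of the diagonal of $N$.

Split $V=U\sqcup V'$, so that both parts contain many places of each frequently occurring type. Sort the $\varphi$ by their restrictions to the places of $V'$. Then apply Cauchy--Schwarz in everything except $U$ and its embeddings. This replaces $U$ by independent copies $U,U'$. It bounds $|\Lambda(f)|^2$ by a constant times a count of pairs $(\varphi,\varphi')$, twisted by $\omega'$. The components $f_v'(\varphi_v,\varphi_v',\ep)$ of the new test function are as follows.
\begin{itemize}
\item For $v\in S$: $f_v(\varphi_v,\ep+\ep')\overline{f_v(\varphi_v',\ep')}$, for any $\ep'$ with $d\ep'=\varphi_v'^*\omega$.
\item For $v\in U$: $f_v(\varphi_v,\ep+\ep^{\rm nr})$ if $\varphi_v'$ is unramified, and $0$ otherwise.
\item For $v\in U'$: $\overline{f_v(\varphi_v',\ep^{\rm nr}-\ep)}$ if $\varphi_v$ is unramified, and $0$ otherwise.
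\item For $v=v_i\in V'$: $\ee(\inv_v\ep)$ if $\varphi_v=\varphi_v'$ has type $\gamma_i$, and $0$ otherwise.
\end{itemize}

The map $x=\varrho(\varphi,\varphi')$ is unramified at $V'$. So it is defined on $\Gamma_{S^+}$, where $S^+=S\cup U\cup U'$. It is surjective, because of its ramification at $U$. Put $\cG_x=\cG^2\times_\Pi\Gamma_{S^+}$. Up to a negligible error,
\begin{equation}\label{CS}
|\Lambda(f)|^2\ll\EE_{U,U'}\sum_x\Lambda_{\cG_x,\omega'}(f'),
\end{equation}
where $x$ runs over the surjections $\Gamma_{S^+}\to\Pi$ over $\Gamma_S$.

The problems on the right have kernel $N'$, are as rich as we require, and have symmetric test functions. If $\cG$ is split with abelian kernel, then so is $\cG_x$. Moreover $\cG_x^{[r-1]}$ maps into $\cG^{[r]}$, because commutators of facet elements give the copies of $[N,N]$ on faces of codimension two. Hence $\omega'$ has degree less than $r-1$.

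\emph{Step 3: evaluation for fixed $x$.}
If $\omega'$ is not a coboundary on $\cG_x$, the term is negligible by induction, and its main term is an empty sum. Suppose instead that $\omega'=d\fb$. Then $\fb$ is a cocycle on the preimage $\mathcal H_x\subseteq\cG_x$ of the diagonal of $\cG^2$, which has index $|A|$. By Lemma \ref{residue}, untwisting by $\fb$ makes $f'$ frobenian of bounded level. So Theorem \ref{core}(2) applies. In both cases we may replace $\Lambda$ by $\Lambda_0$ on the right of \eqref{CS}.

By Lemma \ref{basic}(2), the factor of $\Lambda_0$ at $v_i\in V'$ is, up to a negligible error,
\begin{equation}\label{diag}
\int_{\mathcal H_x\cap C(\gamma_i,\gamma_i)}\ee\big(\partial_{(\gamma_i,\gamma_i)}\fb(g)\big)\,dg.
\end{equation}
The domain is a group containing $\ker x$. So one of these integrals vanishes unless $[N',\ker x]_\fb=0$. By Lemma \ref{descent}, the remaining $\fb$ are parametrised by $\Br(\cG^2/\Pi,\omega')$. This set does not depend on $x$, and by \eqref{HS} it has at most $C^{|S|}$ elements.

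Represent each of its elements by a cochain $\fb_0$ on $\cG^2$ with
\begin{equation}\label{lambda}
d\fb_0=\omega'-\varrho^*\lambda,\qquad\lambda\in Z^3(\Pi,\mu),\quad\lambda|_{\Gamma_S}=0.
\end{equation}
The corresponding class on $\cG_x$ is $\fb_0+\ep_x$, where $d\ep_x=x^*\lambda$. On $\mathcal H_x$, the cochain $\ep_x$ is a cocycle with zero residues. Hence \eqref{diag} does not depend on $x$. Neither does $\kappa(\cG_x)$. The factor at $v\in S^+$ is the average over embeddings of
\[
g_v(x_v,\ep_v)=\frac1{|N'|}\sum_{\varrho(\varphi_v,\varphi_v')=x_v}f_v'\big(\varphi_v,\varphi_v',(\varphi_v,\varphi_v')^*\fb_0+\ep_v\big).
\]
Up to bounded scaling, $g$ is a symmetric test function for $(\Pi,\lambda)$, with varying places $U\cup U'$. Summing over $x$, we obtain, up to a negligible error,
\[
|\Lambda(f)|^2\ll\sum_{(\fb_0,\lambda)}|\Lambda_{\Pi,\lambda}(g)|.
\]

\emph{Step 4: conclusion.}
Suppose first that $\cG=\Pi$. Restricting \eqref{lambda} to the first factor shows that $\lambda$ is cohomologous to $\omega$. Then \eqref{lambda} says that $\lambda$ is additive. Proposition \ref{abelian}(b) completes the first induction.

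In general, the first induction disposes of every $\lambda$ which is not a coboundary. So we may assume that $\lambda=0$. We claim that at $v_i\in U$ the function $g$ has charge
\[
a\mapsto\pm[(1,a),(\gamma_i(\cdot),1)]_{\fb_0}.
\]

To see this, fix a local point $(\varphi_v,\ep_v)$ at $v=v_i$. Take two unramified lifts whose Frobenius images are $h$ and $ah$, with $a\in N$. Let $\Phi$ be the free profinite group on two letters. Map the letters to $h,ah\in\cG$, and map both to $\Fr\in\widehat\ZZ$. On $\Phi$ we have $\omega=d\ep_\Phi$ for some $\ep_\Phi$. Then $\fb_0+\ep_\Phi-\ep_v$ is a cocycle on $\Gamma_v^t\times_{\widehat\ZZ}\Phi$. By Lemma \ref{residue}, its invariants on the two copies of $\Gamma_v^t$ differ by the stated commutator. This proves the claim.

Decompose the components at $U'$ according to their charges. By Proposition \ref{abelian}(a), $\Lambda_{\Pi,0}(g)$ is negligible unless some $\fb\in\Br(\Pi)$ cancels the charges at $U$. In that case, for a suitable sign, the commutator pairing of $\fb_0\pm\varrho^*\fb$ between $N\times1$ and $1\times N$ vanishes. Apply Lemma \ref{descent} to $\cG\to\Gamma_S$, with $\Pi'$ the second copy of $\cG$. It gives $\Br(\cG,\omega)\neq\emptyset$, contrary to the hypothesis on $\omega$.
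\end{proof}

\subsection{Poisson summation over the centre}

\begin{prop}\label{centre}
Let $c\geq2$. If both parts of Theorem \ref{core} hold in class at most $c-1$, then part (2) holds in class $c$.
\end{prop}

\begin{proof}
Let $Z$ be the last non-trivial term of the lower central series of $N$. It is central in $N$ and lies in $[N,N]$. Put $\overline N=N/Z$ and $\overline\cG=\cG/Z$. A set-theoretic section of $\cG\to\overline\cG$ gives a cochain $z:\cG\to Z$ which is the identity on $Z$, with $dz=o\in Z^2(\overline\cG,Z)$. The lifts of a homomorphism $\overline\varphi$ to $\cG$ correspond to the cochains with coboundary $\overline\varphi^*o$.

Let $\cG^\sharp=\widehat Z\rtimes\overline\cG$, with tautological cocycle $u$. Its kernel $\widehat Z\times\overline N$ has class at most $c-1$. Average $f$ over conjugation by $Z$, and apply Lemma \ref{poisson} for each $\overline\varphi$. This identifies $\Lambda(f)$ with the count for $\cG^\sharp$, twisted by $o\cup u$, of the symmetric function
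\[
\widehat f_v(\overline\varphi_v,u_v,\ep_v)=\frac1{|Z|}\sum_{\varphi_v\mapsto\overline\varphi_v}f_v(\varphi_v)\,\ee(\inv_v(\ep_v-\varphi_v^*z\cup u_v)).
\]

Split this count according to the types $\chi_i$ of $u$ at the $v_i$. For each frequently occurring $\gamma$, select many indices with $\gamma_i=\gamma$ and with a common $\chi_i$. Add the other varying places to $S$, to form $S^+$. Let $N^\sharp$ be the normal subgroup of $\cG^\sharp$ generated by the selected types $(\chi_i,\overline\gamma_i)$. It surjects onto $\overline N$.

Now fix the homomorphism modulo $N^\sharp$. It is defined on $\Gamma_{S^+}$, so there are at most $C^{|S|}$ choices. Each choice gives a problem over $S^+$ with kernel $N^\sharp$. This problem is rich, because its group surjects onto $\overline\cG$ and $\widehat Z$ centralises $N^\sharp$.

Suppose that $N^\sharp$ contains a non-zero $\chi\in\widehat Z$. We claim that $o\cup u$ is not a coboundary on $N^\sharp$. If $o\cup u=d\fb'$, then $\fb'-z\cup u$ is a cocycle on $N^\sharp\times_{\overline N}N$. Its commutator pairing with the central element $\chi$ is a character of this group, which restricts to $\pm\chi$ on $Z$. But the derived subgroup is $[N,N]\supseteq Z$, a contradiction. So these terms are negligible by Theorem \ref{core}(1).

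Otherwise $N^\sharp\cong\overline N$. Write $\cG_+$ and $\overline\cG_+$ for the pullbacks to $\Gamma_{S^+}$. Our problems are then the graphs of the cocycles $\mathfrak u\in Z^1(\overline\cG_+,\widehat Z)$ with $\mathfrak u\circ\overline\gamma_i=\chi_i$ at the selected indices.

If $d\overline\fb=o\cup\mathfrak u$, then $\fb=\overline\fb-z\cup\mathfrak u$ is a cocycle on $\cG_+$. Untwisting $\widehat f_v$ by $\overline\fb$ gives
\[
\frac1{|Z|}\sum_{\varphi_v\mapsto\overline\varphi_v}f_v(\varphi_v)\,\ee(\inv_v\varphi_v^*\fb),
\]
which is frobenian of bounded level. So the two parts of Theorem \ref{core} replace each count by its main term, which is a sum over $\overline\fb\in\Br(\overline\cG_+,o\cup\mathfrak u)$.

We claim that, as $\mathfrak u$ ranges over all cocycles, the map $(\mathfrak u,\overline\fb)\mapsto\fb\in\Br(\cG_+)$ is surjective, with fibres of size $|Z|=\kappa(\cG)/\kappa(\overline\cG)$. The commutator pairing of any class on $Z\times N$ factors through $N^{\rm ab}$, so the class is trivial on $Z$. Surjectivity now follows from \eqref{HS} for $\cG_+\to\overline\cG_+$. In the kernel, $\mathfrak u$ runs over the $|Z|/|\widehat Z^{\Gamma_S}|$ coboundaries. Also the kernel of $\Br(\overline\cG_+)\to\Br(\cG_+)$ is $\widehat Z^{\Gamma_S}$, since $\widehat N\to\widehat Z$ is zero. This proves the claim.

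By Lemma \ref{basic}(3), only the $\fb\in\Br(\cG)$ matter. For these, $\mathfrak u$ is defined on $\overline\cG$. The contribution of $(\chi_i)$ is therefore the part of $\Lambda_0(f)$ coming from the classes with $\mathfrak u\circ\overline\gamma_i=\chi_i$ for all $i$. Summing over $(\chi_i)$ completes the proof.
\end{proof}

\section{Counting by general heights}\label{s6}

We return to the notation of Theorem \ref{main}. Put $X=B^a$, $\cL=\log X$ and $Y_0=\exp(\cL^\eta)$, where $\eta>0$ is small and fixed.

\subsection{Analytic input}
Let $K/k$ be Galois of degree at most $d$, with absolute discriminant $D_K$. Let $\chi$ be a non-trivial irreducible character of its Galois group. We use two forms of the Chebotarev theorem.
\begin{itemize}
\item[(C1)] For all $A,\epsilon>0$ we have $\sum_{q_v\leq Y}\chi(\Fr_v)\ll Y(\log Y)^{-A}$, uniformly for $Y\geq\exp(D_K^\epsilon)$. This follows from \cite{LO}, \cite{Stark} and Siegel's theorem.
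\item[(C2)] (Lemke Oliver and Smith \cite[\S1]{LOS}.) For each $\epsilon>0$ there are $c_1,C_1>0$ and a set of exceptional fields, containing $O(Q^\epsilon)$ fields with $D_K\leq Q$, with the following property. If $K$ is not exceptional and $\chi$ is faithful, then
\[
\sum_{q_v\leq Y}\chi(\Fr_v)\ll Y\exp(-c_1\sqrt{\log Y})\qquad\text{for }Y\geq(\log D_K)^{C_1}.
\]
\end{itemize}

\begin{lem}\label{cheb}
Fix $d$ and $A$. There is a collection $\mathcal B$ of finite sets of finite places, with $\sum_{U\in\mathcal B}Q(U)^{-1/2}\ll\cL^{-A}$, such that the following holds. Suppose that $T$ contains no member of $\mathcal B$ and that $\log Q(T)\ll\cL$. If $K$ is unramified outside $T$, then $\sum_{q_v\leq Y}\chi(\Fr_v)\ll Y\cL^{-A}$ for all $Y\geq Y_0$.
\end{lem}

\begin{proof}
Take $\epsilon=1/(4d)$ in (C2). Let $\mathcal B$ consist of the sets $U$ of ramified primes of the exceptional fields with $D_K>\cL^{4dA}$. The bound for the sum holds because $D_K\ll Q(U)^d$. Every $\chi$ is faithful on the Galois group of some subextension, and (C1) or (C2) applies to that field.
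\end{proof}

\begin{lem}\label{LSD}
Let $K$ be unramified outside $T$. Let $\vartheta$ be a class function on $\Gal(K/k)$ with $|\vartheta|\leq d$ and mean $m$. Put $\vartheta(v)=\vartheta(\Fr_v)$ for $v\notin T$ and $\vartheta(v)=0$ for $v\in T$, and extend multiplicatively to squarefree ideals $\fa$. Then for $Y\geq1$ and $\epsilon>0$,
\[
\sum_{\mathrm N\fa\leq Y}\vartheta(\fa)=\frac{c_\vartheta}{\Gamma(m)}Y(\log2Y)^{m-1}+O\big(Q(T)^\epsilon Y(\log2Y)^{\operatorname{Re}m-2}\big),
\]
where
\[
c_\vartheta=(\Res_{s=1}\zeta_k(s))^m\prod_{v\nmid\infty}(1-q_v^{-1})^m(1+\vartheta(v)q_v^{-1})\ll Q(T)^\epsilon.
\]
\end{lem}

\begin{proof}
Apply the uniform Landau--Selberg--Delange theorem \cite[Thm.~13.2]{Kou}, with one main term and parameter $\exp(Q(T)^{\epsilon'})$ for small $\epsilon'$. Its hypothesis on primes is (C1). When $\log Y\leq Q(T)^{2\epsilon'}$, the divisor bound suffices.
\end{proof}

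\subsection{Reduction to local data}
Let $L'\subseteq N$ be normal in $G$, and let $\psi:\Gamma_k\to G/L'$ be a surjection lifting $\pi$. Let $S_\psi$ be the union of $S$ and the places where $\psi$ ramifies, and put $\cG_\psi=G\times_{G/L'}\Gamma_{S_\psi}$.

A \emph{local datum} $\xi$ for $\psi$ is a finite set $T\supseteq S_\psi$ with local lifts $(\varphi_v)_{v\in T}$ of $\psi$. We require that these satisfy $\Omega$, and be ramified with type in $R$ at each $v\in T\setminus S$. Put
\[
H(\xi)=\prod_{v\in T}H_v(\varphi_v),\qquad\fb(\xi)=\sum_{v\in T}\inv_v\varphi_v^*\fb.
\]

Choose $D$ large enough for Theorem \ref{core}, with level $|G|$ and all kernels contained in $N$. Call $v\in T\setminus S$ \emph{large} if $q_v>Y_0$ and its type lies in $M$. Call a $G$-orbit in $N(-1)$ \emph{frequent} if it contains the ramification types of at least $|N|D$ large places. Let $L(\xi)\subseteq L$ be the subgroup generated by the frequent orbits.

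\begin{prop}\label{spectral}
Up to $O(X\cL^{-2})$, the count in Theorem \ref{main} equals
\begin{equation}\label{expansion}
\sum_{L'}\sum_\psi\kappa(\cG_\psi)\sum_{\fb\in\Br(\cG_\psi)}\ \sum_{\substack{\xi:\ H(\xi)\leq B\\L(\xi)=L'}}|L'|^{-|T|}\,\ee(\fb(\xi)).
\end{equation}
\end{prop}

\begin{proof}
The local behaviour of a $G$-extension $\varphi$ determines a group $L'=L(\xi)$, and hence a map $\psi=\varphi\bmod L'$. Conversely, a lift of $\psi$ whose local datum has $L(\xi)=L'$ is surjective, as in Lemma \ref{basic}(1).

On either side, a given set $T$ contributes at most $C^{|T|}$, and $Q(T)\ll X$. By Rankin's trick we may therefore assume that $|T|\ll\log\cL$. Thus $C^{|T|}=\cL^{O(1)}$.

Fix the set of frequent orbits. On both sides, mark an ordered list of $|N|D$ large places in each frequent orbit, and divide by the number of markings. This number depends only on the unmarked part of the datum. Let $S'$ be the set of unmarked places, and let $t$ be the number of marked ones. Fix $\psi$, and fix the unmarked part up to $L'$-conjugacy. The height condition then becomes $\prod_iq_{v_i}\leq Y$, where $Y\ll X/Q(S')$.

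Cut the range of norms above $Y_0$ into intervals of ratio $1+\cL^{-A_1}$. This divides the tuples of marked places into $\cL^{O(1)}$ boxes $P_1\times\dots\times P_t$. For large $A_1$, the boxes meeting the boundary of the height condition contribute $O(X\cL^{-2})$ in total, by the trivial bounds. So do the tuples with coincident places.

In any other box, the count is $\prod_i|P_i|$ times a sum of boundedly many terms $\Lambda(f)$. These belong to the pullback of $\cG_\psi$ to $\Gamma_{S'}$, and there is one for each choice of exact types $\gamma_i$ within their orbits. The problems are $D$-rich, and $f$ is frobenian of level $|G|$. By Theorem \ref{core}(2) and Lemma \ref{basic}(3), the count agrees with the corresponding part of \eqref{expansion}, up to $\cL^{O(1)}X\cE_d(S')^\delta/Q(S')$.

By H\"older's inequality, it suffices to prove that for each box and every $A$,
\[
\sum_{Q(S')\ll X}\frac{\cE_d(S')}{Q(S')}\ll\cL^{-A+O(1)},
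\]
where the $O(1)$ is independent of $A$. By the prime ideal theorem, a given place $v$ lies in $V_d$ with probability at most $\cL^{O(1)}/q_v$. Hence the event that $S'\cup V_d$ contains a given $U\in\mathcal B$ contributes at most $\cL^{O(1)}2^{|U|}/Q(U)$. Lemma \ref{cheb} bounds the sum of these contributions. When no such event occurs, it gives $\Delta_d(S'\cup V_d)\ll\cL^{-A+O(1)}$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{stacky}}
We first show that in \eqref{expansion} we may take $L'=L$ and drop the condition on $L(\xi)$. For this we bound absolutely all terms with $L(\xi)=L''\subsetneq L$ and $L'\in\{L'',L\}$.

Let $U\subseteq T$ consist of the places which are not large places of a frequent orbit. It contains $S_\psi$. Given $U$, there are at most $C^{|U|}$ choices for $\psi$, $\fb$ and $(\varphi_v)_{v\in U}$. Those $U$ which contain a member of $\mathcal B$ contribute $O(X\cL^{-2})$. Each remaining place of $T$ has weight at most
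\[
|L'|^{-1}\#\{(\gamma,g)\in M:\ \gamma\in L''(-1),\ g\mapsto\psi(\Fr_v)\}.
\]
Since $\psi$ is surjective, the mean of this function is less than $b'=b-1/(2|G|)$, and $b'>0$. By Lemma \ref{cheb} and the upper bound for non-negative multiplicative functions \cite{HR}, these places contribute
\[
O\big(Y(\log2Y)^{b'-1}\big),\qquad Y=X/h,\quad h=\prod_{v\in U}H_v(\varphi_v)^a.
\]

Apart from boundedly many places, $U$ consists of places of norm at most $Y_0$ and places of non-minimal weight. So the number of choices with $h\leq y$ is $O(y\cL^{C\eta}/\log2y)$ for $1\leq y\leq X$, with $C$ independent of $\eta$. Dyadic summation gives a total of $O(X\cL^{b'-1+2C\eta})$. This is admissible once $\eta$ is small enough.

Now let $L'=L$. Let $T_0$ consist of $S$ and the places of $T\setminus S$ whose type is not in $M$. Then $T_0\supseteq S_\psi$, and
\[
h=\prod_{v\in T_0}H_v(\varphi_v)^a\gg Q(T_0)^{1+\eta_0}
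\]
for some $\eta_0>0$. Fix $\psi$, $\fb$ and $\xi_0=(\varphi_v)_{v\in T_0}$. For given $T_0$ there are $O(Q(T_0)^\epsilon)$ choices. By Lemma \ref{residue}, the sum over the rest of $\xi$ is $\sum_{\mathrm N\fa\leq X/h}\vartheta_\fb(\fa)$, over squarefree $\fa$ prime to $T_0$, where
\[
\vartheta_\fb(\sigma)=\frac1{|L|}\sum_{\substack{(\gamma,g)\in M\\g\mapsto\psi(\sigma)}}\ee\big(\partial_\gamma\fb(g,\sigma)\big).
\]

The mean of $\vartheta_\fb$ lies in a finite set independent of $\psi$ and $\fb$. It equals $|M|/|G|=b$ if all the residues appearing in this sum vanish, and otherwise its real part is smaller. By Chebotarev, these residues vanish exactly when $\fb\in\Br_M\cX_\psi$.

Moreover, $\Br\cX_\psi/\Br k$ is the direct limit of the groups $\Br(G\times_{G/L}\Gamma_T)$. For a class in $\Br_M\cX_\psi$ and $\gamma$ occurring in $M$, the character $\partial_\gamma\fb$ vanishes on a coset of $\ker(\Gamma_T\to\Gamma_{S_\psi})$, and hence on that kernel. By Lemma \ref{descent},
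\[
\Br_M\cX_\psi/\Br k\subseteq\Br(\cG_\psi).
\]
In particular this group is finite, and its elements vanish on the $M$-integral lifts at every $v\notin S_\psi$.

Apply Lemma \ref{LSD}. The bound for $h$ allows us to sum the error terms over $T_0$. It also allows us to replace $\log(2X/h)$ by $\cL=a\log B$ and to complete the sum. We obtain the asymptotic formula, with the absolutely convergent constant
\[
c=\frac{a^{b-1}}{\Gamma(b)}\sum_\psi\kappa(\cG_\psi)\sum_{\xi_0}\frac{c_{\vartheta_0}}{|L|^{|T_0|}h}\sum_{\fb\in\Br_M\cX_\psi/\Br k}\ee(\fb(\xi_0)).
\]

The fraction $c_{\vartheta_0}/(|L|^{|T_0|}h)$ is the $\tau_\psi$-measure of the set of adelic points which equal $\xi_0$ on $T_0$ and are $M$-integral elsewhere. These sets have positive measure, and they partition the points satisfying $\Omega$ and $R$. Orthogonality of characters now gives \eqref{const}. Finally, any $\varphi\in\mathcal W$ gives a point of $W_\psi^{\Br}$ for $\psi=\varphi\bmod L$, and then $c>0$. \qed

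\section{Proofs of the examples}\label{s7}

In both proofs we partition the homomorphisms according to their image $G$, as in \S1.1. If no decomposition type is permitted for $G$, that part is finite. Otherwise Theorem \ref{main} applies to it.

\begin{proof}[Proof of Corollary \ref{hnp}]
Let $I(\varphi)\subseteq H_2(G_0,\ZZ)$ be generated by the images of $H_2$ of the decomposition groups. By Tate's theorem \cite[\S11.4]{Tate}, the Hasse norm principle fails exactly when $I(\varphi)$ is a proper subgroup.

For a subgroup $I$, the condition $I(\varphi)\subseteq I$ is given by suitable $R$ and $\Omega$. Its exponents $(a,b)$ are non-decreasing in $I$, in the lexicographic order. By M\"obius inversion, the count with $I(\varphi)=I$ is $(c+o(1))B^a(\log B)^{b-1}$, for some $c\geq0$.

Suppose that one such $\varphi$ exists. Prescribe its behaviour at finitely many places whose decomposition groups generate $I$. Theorem \ref{main} then shows that $c>0$. Now sum over $G$ and over the proper subgroups $I$.
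\end{proof}

\begin{proof}[Proof of Corollary \ref{selmer}]
A character $\chi$ with $m$ cocycles in $J^\chi[2^r]$ is the same as a homomorphism to
\[
J[2^r]^m\rtimes(\{\pm1\}\times\Gal(F/k))
\]
lifting $\Gamma_k\to\Gal(F/k)$. Here we take $n=2^r$ and $F=k(J[2^{r+1}],\mu_n)$. Let $S$ contain the places of bad reduction.

At a place $v\notin S$ where $\chi$ is unramified, the Selmer condition is that the cocycle be unramified. Where $\chi$ ramifies, we have $J^\chi(k_v)[2^\infty]=J(k_v)[2]$. The condition is then that the cocycle become a coboundary in $J^\chi[2^{r+1}]$. This depends only on the decomposition type.

Apply Theorem \ref{main} with $w=1$, and with the height given by the conductor of $\chi$. For all but finitely many $\chi$, each cohomology class contains $|J[2^r]|/|J(k)[2]|$ cocycles. The asymptotic follows, and $b\geq1$ because every summand is at least $1$.
\end{proof}

\end{document}
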